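\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage[margin=28mm]{geometry}

\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Ex}{\mathbf{E}}
\newcommand{\vG}{\underline{G}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\Irr}{\mathrm{Irr}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\ch}{\mathrm{ch}}
\newcommand{\ZB}{\mathbf{Z}}

\newtheorem{quest}{Question}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\title{Giant orbits of mapping class groups over finite fields}
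\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 20G40; Secondary 14M35, 20P05, 57K20}

\begin{document}

\begin{abstract}
Let $G$ be a simply connected finite group of Lie type of bounded rank and large characteristic. We prove that two random pairs in $G$ with the same commutator are almost always Nielsen equivalent. This extends the giant orbit theorem of Bourgain, Gamburd and Sarnak from $\SL_2$ to all root systems.

Our second main result is that the mapping class group of a closed surface of fixed genus $g\ge 2$ has an orbit containing almost all conjugacy classes of homomorphisms from the surface group to $G$, provided that $G$ has rank at least two when $g=2$. These are finite field analogues of the ergodicity theorems of Goldman and of Pickrell and Xia.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $G$ be a group and write $[x,y]=xyx^{-1}y^{-1}$. For $g\ge1$ define
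$$\mu_g\colon G^{2g}\to G,\qquad \mu_g(x_1,y_1,\ldots,x_g,y_g)=[x_1,y_1]\cdots[x_g,y_g],$$
and put $R_g(d)=\mu_g^{-1}(d)$. The automorphisms of the free group $F_{2g}$ which fix this word form a group $\Gamma_g$, the mapping class group of a surface of genus $g$ with one boundary component. It acts on each $R_g(d)$. Pairs in one $\Gamma_1$-orbit are Nielsen equivalent. If $\pi_g$ is the fundamental group of the closed surface, then $R_g(1)=\Hom(\pi_g,G)$, and the action of $\Gamma_g$ on $R_g(1)/G$ is that of the mapping class group of the closed surface.

For compact Lie groups these actions are well understood. Goldman \cite{Go2} proved ergodicity for $\mathrm{SU}_2$, and Pickrell and Xia \cite{PX} proved it for general compact groups.

For finite groups of Lie type, work has centered on $\SL_2$ and $g=1$. McCullough and Wanderley \cite{MW} conjectured that the commutator essentially determines the Nielsen class of a generating pair of $\SL_2(q)$. Bourgain, Gamburd and Sarnak \cite{BGS} recast this as strong approximation for Markoff surfaces, and showed that one orbit contains almost all points modulo a large prime. Chen \cite{Ch} then proved transitivity for the Markoff surface itself; see also \cite{Ma}.

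Much less is known in higher rank. Garion and Shalev \cite{GS} used commutators to show that pairs in a large finite simple group fall into many Nielsen classes. For triples there is a single large class \cite{Pak}. For a fixed simple group and genus tending to infinity, Dunfield and Thurston \cite{DT} showed that the orbits on surjections from $\pi_g$ are classified by a Schur invariant. When the genus is fixed, no such exact statement can hold, since there are surjections with very small orbits \cite{FL,CLT}. The natural analogue of ergodicity is therefore the existence of a giant orbit. We fix a root system and let the field grow.

\begin{quest}\label{Q1}
Are almost all pairs with a given commutator Nielsen equivalent, for almost all values of the commutator?
\end{quest}

\begin{quest}\label{Q2}
Does the mapping class group of a closed surface of fixed genus have an orbit containing almost all representations with a given Schur invariant?
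\end{quest}

To our knowledge, neither question has been answered for any root system of rank greater than one. We answer both in large characteristic.

Throughout, $\Phi$ is an irreducible root system of rank $r$, and $\vG$ is a simply connected simple algebraic group with root system $\Phi$. When $\vG$ is defined over $\F_q$, split or not, we write $G=\vG(\F_q)$. In both theorems $q$ is any power of a prime $p\ge p_0$. The constants $p_0$ and $\delta>0$ depend only on $\Phi$, and implicit constants depend only on $\Phi$ and $g$.

\begin{thmA}
Let $g\in\{1,2\}$. For all $d\in G$ outside a set of proportion $O(q^{-\delta})$, the group $\Gamma_g$ has an orbit containing a proportion $1-O(q^{-\delta})$ of $R_g(d)$.
\end{thmA}

\begin{thmB}
\begin{enumerate}[\rm(i)]
\item If $g\ge3$, then for every $d\in G$ the group $\Gamma_g$ has an orbit containing a proportion $1-O(q^{-\delta})$ of $R_g(d)$.
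\item If $r\ge2$ and $d\in\ZB(G)$, the same holds for the action of $\Gamma_2\times G$ on $R_2(d)$, where $G$ acts by conjugation.
\end{enumerate}
\end{thmB}

The homomorphisms from $\pi_g$ to the simple group $G/\ZB(G)$ with Schur invariant $d\in\ZB(G)$ form the image of $R_g(d)$, under a map whose fibers all have the same size. Thus Theorem B answers Question~\ref{Q2}, except for closed surfaces of genus two in rank one. There our argument fails, and we expect a real exception, in view of the invariant found by March\'e and Wolff \cite{MaW} over the reals. We prove nothing in small characteristic, and we do not describe the small orbits.

The method comes from the paper of Larsen, Shalev and Tiep on products of normal subsets \cite[\S\S3--4]{LST}. They show that a correspondence over $\F_q$ mixes by doubling it repeatedly with the Cauchy--Schwarz inequality, until its generic fiber is geometrically irreducible and the Lang--Weil estimate applies. We apply this to the twist flows of Goldman. In \cite{LST} the eventual irreducibility comes from character bounds. Here it comes from geometry, and in particular from the following result, which may be of independent interest: \emph{the generic fiber of the commutator map is simply connected} (Theorem~\ref{simply}).

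Several other ideas are borrowed. The passage from flows to Dehn twists through elements of nearly maximal order is the ``cage'' of \cite{BGS}. The density statements in Propositions~\ref{dense1} and~\ref{generic2} are algebraic counterparts of results in \cite{PX}. The coordinates used for Theorem~\ref{simply} are those of Fock and Goncharov \cite{FG}. Stabilizing sequences of covers, as in Lemma~\ref{chains}, appear in work of Koll\'ar \cite{Kol}.

Section 2 collects counting estimates, and Section 3 gives the mixing criterion. Section 4 studies the commutator map in characteristic zero. Theorem A is proved in Section 5 for $g=1$ and in Section 6 for $g=2$. Section 6 also contains part (ii) of Theorem B, and Section 7 contains part (i).

\section{Counting estimates}

Finite sets carry the uniform probability measure, and closeness of distributions refers to total variation. The exponent $\delta$ may decrease from line to line. We put $n=\dim\vG$, and call $(x_i,y_i)$ the $i$th \emph{handle} of a point of $G^{2g}$.

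Varieties are geometrically irreducible. Call a morphism of varieties \emph{regular} if it is dominant with geometrically irreducible generic fiber. We use the Lang--Weil estimate in the following form \cite[\S\S2--3]{LST}. In a bounded family of regular morphisms over finite fields, the image of the uniform distribution on $\F_q$-points is $O(q^{-1/2})$-close to uniform. Conversely, if these images approach the uniform distribution over the extensions of a given finite field, then the morphism is regular \cite[Proposition 2.1]{LST2}.

All our varieties are built from $\vG$ using words, centralizers and the adjoint quotient. They form bounded families, and they do not depend geometrically on the $\F_q$-form of $\vG$. One of our morphisms is therefore regular in characteristic zero if and only if it is regular in all large characteristics.

We also use the standard bounds \cite{LS,FuG}
\begin{equation}\label{chars}
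|\Irr(G)|\ll q^r,\qquad \chi(1)\gg q^r\quad(\chi\ne1),\qquad |\chi(y)|^2\le|C_G(y)|\ll q^r,
\end{equation}
the last for regular semisimple $y$. Let $\nu_g$ be the density of the distribution of $\mu_g$ on $G$.

\begin{lem}\label{counts}
\begin{enumerate}[\rm(i)]
\item We have $\|\nu_g-1\|_2\ll q^{-1/2}$, and $\nu_g=1+O(q^{-1})$ for $g\ge2$.
\item For $i<g$, any $i$ consecutive handles of a random point of $R_g(d)$ are $O(q^{-1/2})$-close to uniform in $G^{2i}$.
\item If $\cC$ is a normal set of regular semisimple elements, a random point of $R_2(d)$ has $y_1\in\cC$ with probability $(1+O(q^{-1}))|\cC|/|G|$.
\item In characteristic zero, $\mu_1$ is regular and every geometric fiber of $\mu_2$ is irreducible.
\end{enumerate}
\end{lem}

\begin{proof}
Frobenius' formula gives $\nu_g=\sum_\chi\chi/\chi(1)^{2g-1}$, and $\sum_{\chi\ne1}\chi(1)^{-2}\ll q^{-r}$ by \eqref{chars}. This proves (i).

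In (ii), the handles have density $\nu_{g-i}(c^{-1}d)/\nu_g(d)$, where $c$ is the product of their commutators. Its distance from $1$ in $L^1$ is $O(\|\nu_i\|_2\|\nu_{g-i}-1\|_2+q^{-1})$.

If $y_1$ is uniform in the class of $y$ and the other coordinates are uniform, the density of $\mu_2$ at $d$ is $\sum_\chi|\chi(y)|^2\bar\chi(d)/\chi(1)^3=1+O(q^{-r})$. This gives (iii).

Finally, (i) shows that in every positive characteristic $\mu_1$ is regular and each fiber of $\mu_2$ has a single component of dimension at least $3n$. These fibers have no smaller components, being cut out locally by $n$ equations in $\vG^4$. Part (iv) follows.
\end{proof}

\begin{lem}\label{cyclic}
There is an integer $e=e(\Phi)\ge1$ such that, for large $q$, the set
$$\cC=\{x\in G\text{ regular semisimple}\mid z^e\in\langle x\rangle\text{ for all }z\in C_G(x)\}$$
has density $\varrho\gg1/\log q$.
\end{lem}

\begin{proof}
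There is a maximal torus $T$ on whose cocharacter lattice $\Lambda$ Frobenius acts as $q\psi$, where $\psi$ has finite order and squarefree characteristic polynomial. In types $A_r$ and ${}^2\!A_r$ take the polynomial $(X^{r+1}-1)/(X-1)$ and its image under $X\mapsto-X$. In type $D_r$ take $X^r-1$, and in types $B_r$, $C_r$, ${}^2\!D_r$ take $X^r+1$. In types $G_2$, ${}^3\!D_4$, $F_4$, $E_6$, ${}^2\!E_6$, $E_7$, $E_8$ take the products of cyclotomic polynomials $\phi_6$, $\phi_{12}$, $\phi_{12}$, $\phi_9$, $\phi_{18}$, $\phi_2\phi_{18}$, $\phi_{30}$.

Then $\Lambda$ has a cyclic $\Z[\psi]$-submodule of finite index, and we let $e$ be a common multiple of these indices over all forms of $\vG$. The image of the submodule in $T(\F_q)\cong\Lambda/(q\psi-1)\Lambda$ is a quotient of $\Z[\psi]/(q\psi-1)$, so it is a cyclic group. It contains all $e$th powers and has $\gg q^r/\log q$ generators. Only $O(q^{r-1})$ elements of $T(\F_q)$ fail to be regular. Taking conjugates gives the result.
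\end{proof}

We fix $e$, $\cC$ and $\varrho$ from now on.

\begin{lem}\label{spread}
For $J=\lfloor q^{1/2r}\rfloor$, the function $J^{-1}\sum_{j=1}^J1_{\cC}(yx^j)$ on $G^2$ is within $O(q^{-\delta})$ of $\varrho$ in $L^2$.
\end{lem}

\begin{proof}
Write $f=1_\cC-\varrho=\sum_{\chi\ne1}a_\chi\chi$. For $i<j$,
$$\Ex_{x,y}\,f(yx^i)f(yx^j)=\Ex_x\sum_{\chi\ne1}|a_\chi|^2\frac{\chi(x^{j-i})}{\chi(1)}.$$
By \eqref{chars}, the sum is $O(q^{-r/2})$ when $x^{j-i}$ is regular semisimple. On a maximal torus, the $m$th power map has fibers of size at most $m^r$. Hence $x^{j-i}$ fails to be regular semisimple with probability $O(J^r/q)$. The squared distance is therefore $O(J^{-1}+q^{-1/2})$.
\end{proof}

\section{Correspondences which mix}

Let $Z$ be a variety over an algebraically closed field $k$ of characteristic zero. A \emph{step} on $Z$ is a variety $E$ with regular morphisms $s,t\colon E\to Z$ and a rational map $\iota$ from $Z$ to the smooth locus of $E$ such that $s\iota=t\iota=\mathrm{id}$.

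Fix two steps $E_1,E_2$. A \emph{chain} is a sequence of points of $E_1,E_2,E_1,\ldots$, each starting (via $s$) where its predecessor ends (via $t$). The generic chains of length $m$ form a variety $W_m$.

Let $k'$ be an algebraic closure of $k(Z)$, and let $\rho_0\in Z(k')$ be the generic point. The closure of the set of endpoints of generic chains of length $m$ from $\rho_0$ is irreducible. Because of $\iota$, it contains $\rho_0$ and increases with $m$. It is therefore eventually equal to a fixed subvariety $V\subseteq Z_{k'}$. The generic point $v$ of $V$ is generic in $Z$ over $k$, and $t(s^{-1}(v))\subseteq V$ for both steps.

We call the steps \emph{transitive} if $V=Z_{k'}$. In that case every function which is constant along both steps is constant.

A \emph{cover} is a finite extension $L$ of $k'(Z)$. Its pullbacks $s^*L$ and $t^*L$ to $k'(E)$ are fields of the same degree, since $s$ and $t$ are regular. We call $L$ \emph{invariant} if $s^*L\cong t^*L$ over $k'(E)$ for both steps.

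\begin{lem}\label{chains}
If the steps are transitive and every invariant cover is trivial, then the map $W_m\to Z\times Z$ given by the two ends of a chain is regular for all large $m$.
\end{lem}

\begin{proof}
Let $W_m'$ be the variety of generic chains from $\rho_0$. For large $m$ it dominates $Z_{k'}$. Let $L_m$ be the algebraic closure of $k'(Z)$ in $k'(W'_m)$, and let $d_m$ be its degree. We must show that $d_m=1$ for large $m$.

Let $E$ be the step used next. Then $W'_{m+1}\to E$ is generically the base change of $W'_m\to Z$ by $s$. So the algebraic closure of $k'(E)$ in $k'(W'_{m+1})$ is $s^*L_m$. This field contains $t^*L_{m+1}$. Thus $d_{m+1}\le d_m$, with equality only if $s^*L_m=t^*L_{m+1}$.

For large $m$ equality always holds. The isomorphism extends to the corresponding \'etale covers of an open subset of $E$ meeting the image of $\iota$. Restricting along $\iota$ gives $L_m\cong L_{m+1}$. Hence $L_m$ is invariant, and so trivial.
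\end{proof}

We need two kinds of step.

\smallskip
\emph{Fiber steps.} Given a regular morphism $\pi\colon Z\to X$, let $E$ be the component of $Z\times_XZ$ which dominates $X$, and let $\iota$ be the diagonal. Suppose $s^*L\cong t^*L$. Fixing the second coordinate, we see that $L$ splits on the geometric generic fiber of $\pi$. By Galois theory, $L$ is then induced from a finite extension of $k'(X)$. Over $\F_q$, the associated operator is conditional expectation with respect to $\pi$.

\smallskip
\emph{Twist steps.} A \emph{flow} on $Z$ consists of a morphism $w\colon Z\to\vG$, generically regular semisimple, together with an algebraic action $\rho\mapsto z\cdot\rho$ of the elements $z\in C_{\vG}(w(\rho))$ which preserves $w$. Its \emph{twist} is the automorphism $\tau(\rho)=w(\rho)\cdot\rho$. Let
$$E=\{(\rho,z)\mid w(\rho)\text{ regular semisimple},\ z\in C_{\vG}(w(\rho))\},$$
with $s(\rho,z)=\rho$ and $t(\rho,z)=z^e\cdot\rho$. The fibers of $s$ and $t$ are tori, and $\iota$ is the section $z=1$. If $s^*L\cong t^*L$, then restriction to the section $z=w(\rho)$ gives $(\tau^e)^*L\cong L$. In particular, the branch divisor of $L$ is stable under $\tau^e$.

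Over $\F_q$, the associated operator $P$ averages over the points $z^e\cdot\rho$ with $z\in C_G(w(\rho))$. Where $w(\rho)$ is not regular semisimple, we let $P$ act as the identity. Then $P$ is an orthogonal projection. By the definition of $\cC$,
\begin{equation}\label{cage}
\text{if $A$ is $\tau$-stable, then the indicator of $A\cap w^{-1}(\cC)$ is fixed by $P$.}
\end{equation}

\smallskip
The following is a form of the doubling argument of \cite[Theorems 3.3 and 4.3]{LST}.

\begin{thm}\label{mix}
Let $\mathcal Z\to\mathcal B$ be one of our regular morphisms, with two fiber or twist steps which preserve its fibers. Suppose that in characteristic zero the hypotheses of Lemma~\ref{chains} hold on the geometric generic fiber. Let $P_1,P_2$ be the associated operators on $L^2(\mathcal Z(\F_q))$, and let $P_0$ be conditional expectation with respect to $\mathcal B(\F_q)$. If $p$ is large, $|f_i|\le1$ and $P_if_i=f_i$ for $i=1,2$, then
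$$\langle f_1,f_2\rangle=\langle P_0f_1,P_0f_2\rangle+O(q^{-\delta}).$$
\end{thm}

\begin{proof}
Let $m$ be a power of $2$ so large that Lemma~\ref{chains} applies to chains of length $2m+1$. Its conclusion persists in large characteristic.

Start at a random point of $\mathcal Z(\F_q)$ and take $2m+1$ alternating random steps. By Lang--Weil, the resulting chain is $O(q^{-1/2})$-close to uniform on the variety of chains. Its two ends are therefore $O(q^{-1/2})$-close to a pair of points which are conditionally independent over $\mathcal B(\F_q)$. Put $f=f_1-P_0f_1$ and $M=P_1P_2P_1$. Since $P_0f=0$, we obtain
$$\langle f,M^mf\rangle\ll q^{-1/2}.$$
The Cauchy--Schwarz inequality gives $\langle f,M^if\rangle^2\le\|f\|_2^2\langle f,M^{2i}f\rangle$. Applying this for $i=1,2,4,\ldots,m/2$ yields
$$\|P_2f\|_2^2=\langle f,Mf\rangle\ll q^{-1/2m}.$$
The difference to be estimated is $\langle f,f_2\rangle=\langle P_2f,f_2\rangle$.
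\end{proof}

\section{Fibers of the commutator map}

In this section $\vG$ is a complex group, with Lie algebra $\fg$, maximal torus $T$, Weyl group $W$ and Coxeter number $h$. We write $\fg^x$ for the fixed space of $\Ad\,x$. Recall that $\vG^m$ is simply connected, and that its coordinate ring is factorial with only constant units.

On $\vG^2$ there are two flows preserving $\mu_1$:
$$(x,y)\mapsto(x,yz)\quad(z\in C_{\vG}(x)),\qquad (x,y)\mapsto(xz,y)\quad(z\in C_{\vG}(y)).$$
Their twists $\tau_1(x,y)=(x,yx)$ and $\tau_2(x,y)=(xy,y)$ belong to $\Gamma_1$.

\subsection{Transitivity}
Let $\sigma\in N(T)$ represent a Coxeter element. This element has no non-zero fixed vector in $\ft$, and it permutes $\Phi$ in $r$ orbits of length $h$ \cite{Ko}. Hence all elements of $T\sigma$ are conjugate under $T$, and $\sigma$ has finite order. Each orbit contributes at most one dimension to $\fg^\sigma$, while $\dim\fg^\sigma\ge r$. Therefore:
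\begin{equation}\label{cox}
\begin{array}{l}
\text{$\sigma$ is regular semisimple, and $\fg^\sigma$ has a basis with one vector for each}\\
\text{orbit, whose components are non-zero exactly at the roots of that orbit.}
\end{array}
\end{equation}
The same holds for every element of $T\sigma^{\pm1}$.

\begin{lem}\label{span}
For generic $(a,x,y)\in\vG^3$ we have
$$\dim\sum_{j\in\Z}\fg^{yx^j}\ge n-r,\qquad \fg^{axyx^{-1}}+\sum_{j\in\Z}\fg^{axy^j}=\fg.$$
\end{lem}

\begin{proof}
By semicontinuity, it is enough to check each claim at one point where all the words involved are regular semisimple. Let $u$ generate a Zariski dense subgroup of $T$. Then $\sum_j\fg^{\sigma u^j}=\sum_{z\in T}\fg^{\sigma z}$. This space is $T$-stable, so by \eqref{cox} it is the sum of all the root spaces. Take $(x,y)=(u,\sigma)$ for the first claim, and $(a,x,y)=(1,\sigma,u)$ for the second.
\end{proof}

\begin{prop}\label{dense1}
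The two twist steps are transitive on the geometric generic fiber $Z$ of $\mu_1$.
\end{prop}

\begin{proof}
The variety $V$ is stable under both flows. Let $V'$ be the closure of its projection to the first coordinate, and let $(x,y)$ be its generic point. This point is generic in $\vG^2$ over $\C$. For each $j$, the coset $xC_{\vG}(yx^j)$ lies in $V'$ and passes through the smooth point $x$. By Lemma~\ref{span}, $\dim V'\ge n-r$. The generic fiber of $V\to V'$ contains a coset of a maximal torus, so $\dim V\ge n=\dim Z$.
\end{proof}

\begin{lem}\label{smooth}
The morphism $\mu_1$ is smooth at $(x,y)$ if and only if $\fg^x\cap\fg^y=0$. This holds outside a subset of codimension at least $2$.
\end{lem}

\begin{proof}
The criterion is well known \cite{Go1}. If $x$ is regular semisimple and $\fg^x\cap\fg^y\ne0$, then $y$ lies in one of the finitely many proper Levi subgroups containing $C_{\vG}(x)$. Each has codimension at least $2$. The same holds with $x$ and $y$ interchanged. The pairs in which neither element is regular semisimple also have codimension $2$.
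\end{proof}

\begin{lem}\label{hyper}
Consider a flow on $\vG^m$ with $w$ dominant. If a hypersurface is stable under $\tau^e$, then its reduced equation $f$ is invariant under the flow.
\end{lem}

\begin{proof}
Since the units are constant, $f\circ\tau^e=\lambda f$ for some $\lambda\in\C^\times$. For $\rho$ outside a countable union of proper subvarieties, $w=w(\rho)$ is regular semisimple and no non-trivial character $\theta$ of $C_{\vG}(w)$ satisfies $\theta(w^e)=\lambda$. But every character occurring in the function $z\mapsto f(z\cdot\rho)$ satisfies this equation. So this function is constant for a dense set of $\rho$.
\end{proof}

\subsection{Simple connectivity}

\begin{thm}\label{simply}
The geometric generic fiber of $\mu_1$ has no non-trivial connected finite \'etale cover.
\end{thm}

\begin{proof}
Inverting both variables, we may use the commutator $c=x^{-1}y^{-1}xy$. It is unchanged by $y\mapsto zy$ for $z\in C_{\vG}(x)$, and by $x\mapsto zx$ for $z\in C_{\vG}(y)$.

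Let $B=TU$ be a Borel subgroup, with opposite $B^-$. Put $Y=\{(x,y)\mid c\in B\}$, and let $\kappa\colon Y\to T$ send $(x,y)$ to the class of $c$ modulo $U$. If $u\in T$ is regular, then $U$ acts simply transitively on $uU$ by conjugation. Hence the geometric generic fiber $Y_0$ of $\kappa$ is the product of $U$ with the fiber in question. It is smooth, and it is irreducible by Lemma~\ref{counts}(iv). It suffices to prove the theorem for $Y_0$.

\smallskip
(i) \emph{Coordinates.} Let $\omega_1,\ldots,\omega_r$ be the fundamental weights, and let $\dot w_0$ represent the longest element of $W$. For $\gamma\in U\dot w_0uU$ with $u\in T$, put $\Delta_i(\gamma)=\omega_i(u)$. This extends to a matrix coefficient of the $i$th fundamental representation, formed from highest weight vectors of that representation and its dual.

A \emph{decorated flag} is a point of $\vG/U$. If $A=\gamma U$ and $A'=\gamma'U$ have opposite underlying flags, define $\eta(A,A')\in T$ by $\gamma^{-1}\gamma'\in U\dot w_0\eta(A,A')U$. The group $\vG$ acts freely on such pairs, and $\eta$ classifies the orbits.

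Let $\Omega\subset Y$ be the open set on which $x,y,xy\in B\dot w_0B$. To a point of $\Omega$ attach
$$A_0=U,\qquad A_1=xU,\qquad A_2=xyU,\qquad A_3=yU,$$
with underlying flags $F_0,\ldots,F_3$. Since $xy=yxc$, we have $x(F_0,F_3)=(F_1,F_2)$ and $y(F_0,F_1)=(F_3,F_2)$. Put $\eta_j=\eta(A_0,A_j)$. Then
\begin{equation}\label{eta}
\eta(A_1,A_2)=\eta_3,\qquad \eta(A_3,A_2)=\eta_1\kappa.
\end{equation}

Conversely, suppose that $A_1,A_2,F_3$ are given, with $F_2$ opposite to $F_0$, and with $F_1,F_3$ opposite to both $F_0$ and $F_2$. The first equation in \eqref{eta} determines $A_3$. There is a unique $x$ taking $(A_0,A_3)$ to $(A_1,A_2)$, and a unique $y$ taking $(A_0,F_1)$ to $(A_3,F_2)$. Then $xyB=F_2=yxB$, so $(x,y)\in\Omega$. Moving $F_2$ to $B^-$ by an element of $U$, and recording $\eta_1,\eta_2,F_1,F_3$, we obtain
$$\Omega\cong U\times T\times T\times N\times N,$$
where $N$ is the variety of flags opposite to both $B$ and $B^-$.

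The variety $N$ is the complement of $r$ Schubert divisors in an affine space. So it is factorial, and its units modulo constants are freely generated by the equations $m_1,\ldots,m_r$ of these divisors. Up to reindexing and to monomials in $\eta_1,\eta_2$, the functions $\omega_i(\eta(A_1,A_2))$ are the $m_i(F_1)$. Up to reindexing and to monomials in $\eta_2,\eta_3$, the functions $\omega_i(\eta(A_3,A_2))$ are the $m_i(F_3)$. By \eqref{eta}, the units of $\Omega$ are generated by the constants, the characters of $\kappa$, and the functions
$$\Delta_i(x),\qquad\Delta_i(y),\qquad\Delta_i(xy)\qquad(1\le i\le r).$$

Furthermore, $N\cong U\cap B^-\dot w_0B^-$ has an open subset $N^\circ$ isomorphic to a torus \cite[Theorem 1.2]{FZ}. Let $\Omega^\circ=U\times T\times T\times N^\circ\times N^\circ$. The $m_i$ are independent monomials on $N^\circ$, so they can take arbitrary non-zero values simultaneously.

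It follows that every prime divisor of $\Omega\smallsetminus\Omega^\circ$ dominates $T$ under $\kappa$. Indeed, such a divisor constrains only one of $F_1,F_3$. If $F_3$ is free, then $\eta(A_3,A_2)$ is arbitrary for given $\eta_1,\eta_2,\eta_3$. If $F_1$ is free, then $\eta_1$ is arbitrary for given $\eta_2,\eta_3,F_3$. In either case \eqref{eta} shows that $\kappa$ is arbitrary.

\smallskip
(ii) \emph{Reduction to a cyclic cover.} On $\Omega^\circ$, the map $\kappa$ is a translate of a homomorphism from the torus factor, as is any morphism from such a variety to $T$. Therefore $Y_0\cap\Omega^\circ$, which is non-empty and irreducible, is the product of an affine space and a torus. Its finite \'etale covers are abelian, and are obtained by extracting roots of monomials.

Suppose that $Y_0$ has a non-trivial connected finite \'etale cover. Then it has one of prime degree $\ell$, given by the $\ell$th root of a monomial $\varphi$ on $\Omega^\circ$. The divisor of $\varphi$ on $Y_0$ is divisible by $\ell$. By the last paragraph of (i), so is its divisor on $\Omega$. As $\Omega$ is factorial, we may change $\varphi$ by an $\ell$th power and a function of $\kappa$ to arrange that
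$$\varphi=\prod_{i=1}^r\Delta_i(x)^{a_i}\Delta_i(y)^{b_i}\Delta_i(xy)^{e_i},\qquad 0\le a_i,b_i,e_i<\ell.$$
We show that all the exponents vanish, which gives a contradiction.

\smallskip
(iii) \emph{Restriction to the flows.} Say that a non-zero Laurent polynomial is \emph{divisible} if its divisor on the torus is divisible by $\ell$. This is a closed condition on non-zero Laurent polynomials with support in a fixed finite set.

Locally on $Y_0$, the function $\varphi$ is a unit times an $\ell$th power. So for generic $(x,y)\in\Omega$, the function $z\mapsto\varphi(x,zy)$ on $C_{\vG}(x)$ is divisible. It never vanishes at $z=1$, and $\Omega$ is irreducible. Hence it is divisible for every $(x,y)\in\Omega$ with $x$ regular semisimple.

Let $T'$ be a maximal torus in general position with respect to $B$, and put $D_i=\Delta_i|_{T'}$. The characters occurring in $D_i$ are weights of the $i$th fundamental representation, and every extremal weight occurs. General elements $x,y\in T'$ give a point of $\Omega$, so
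$$\prod_iD_i(zy)^{b_i}\cdot\prod_iD_i(zxy)^{e_i}$$
is divisible. For general $x$ the two products have no common factor, so each is divisible.

Label the weights of $T'$ using a Borel subgroup containing it. Fix $i$, and take initial forms with respect to a coweight which vanishes on the simple root $\alpha_i$ and is positive on the other simple roots. For $j\ne i$, the initial form of $D_j$ is a monomial. That of $D_i$ is a binomial with weights $\omega_i$ and $\omega_i-\alpha_i$, whose divisor is reduced and non-empty. Divisibility passes to initial forms, so $\ell$ divides $b_i$ and $e_i$. Thus $b_i=e_i=0$ for all $i$. The same argument, applied to $x\mapsto zx$, gives $a_i=0$.
\end{proof}

\begin{cor}\label{cover1}
On the geometric generic fiber $Z$ of $\mu_1$, every cover which is invariant for the two twist steps is trivial.
\end{cor}

\begin{proof}
The branch divisor of such a cover is stable under $\tau_1^e$ and $\tau_2^e$. Suppose that it is non-empty. By specialization, there is a non-empty stable hypersurface of $Z$ defined over the algebraic closure of $\C(\vG)$. The union of its Galois conjugates is the generic fiber of a stable hypersurface in $\vG^2$.

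By Lemma~\ref{hyper}, the equation of this hypersurface is invariant under both flows. By Proposition~\ref{dense1}, it is constant on $Z$, which is absurd. So the cover is unramified in codimension one. It is \'etale by purity of the branch locus, and trivial by Theorem~\ref{simply}.
\end{proof}

\section{The one-holed torus}

We return to $G=\vG(\F_q)$, with $p$ large. For $A\subseteq G^{2g}$, let $\mathbf P_d(A)$ be the proportion of $R_g(d)$ which lies in $A$. We write $\Ex_d$ for the average over $d$ with density $\nu_g$, and $A^c$ for the complement of $A$.

If a group acts on a finite set and its largest orbit has proportion $\alpha$, then some union of orbits has proportion $\beta$ with
\begin{equation}\label{split}
1-\alpha\le6\beta(1-\beta).
\end{equation}
Indeed, take the largest orbit if $\alpha\ge1/2$. Otherwise take a union of orbits with $1/4\le\beta\le3/4$.

By \eqref{split}, Lemma~\ref{counts}(i) and Markov's inequality, Theorem A reduces to the estimate
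\begin{equation}\label{goal}
\Ex_d\,\mathbf P_d(A)\mathbf P_d(A^c)\ll q^{-\delta}\qquad\text{for every $\Gamma_g$-stable }A\subseteq G^{2g}.
\end{equation}

\begin{proof}[Proof of Theorem A for $g=1$]
By Proposition~\ref{dense1} and Corollary~\ref{cover1}, Theorem~\ref{mix} applies to $\mu_1$ and the two twist steps. The sets
$$A_1=A\cap\{x\in\cC\},\qquad A_2=A^c\cap\{y\in\cC\}$$
are disjoint. By \eqref{cage}, their indicators are fixed by $P_1$ and $P_2$ respectively. Hence
$$\Ex_d\,\mathbf P_d(A_1)\mathbf P_d(A_2)\ll q^{-\delta}.$$

The twist $\tau_1$ preserves $A^c$ and each $R_1(d)$. So $\mathbf P_d(A_2)$ is the average over $R_1(d)$ of
$$1_{A^c}(x,y)\cdot J^{-1}\sum_{j=1}^J1_\cC(yx^j).$$
By Lemma~\ref{spread}, the functions $\mathbf P_d(A_2)$ and $\varrho\,\mathbf P_d(A^c)$ of $d$ differ by $O(q^{-\delta})$ in $L^2$. Using $\tau_2$, the same holds for $\mathbf P_d(A_1)$ and $\varrho\,\mathbf P_d(A)$. Therefore
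$$\varrho^2\,\Ex_d\,\mathbf P_d(A)\mathbf P_d(A^c)\ll q^{-\delta}.$$
Since $\varrho\gg1/\log q$, this proves \eqref{goal}.
\end{proof}

For $g=1,2$, let $\cO_g\subseteq G^{2g}$ be the union of the $\Gamma_g$-orbits which fill more than half of their fiber. It is stable under conjugation. By \eqref{split}, the estimate \eqref{goal} implies that its complement has proportion $O(q^{-\delta})$.

\section{Surfaces of genus two}

On $\vG^4$ put
$$c_i=[x_i,y_i],\qquad a=y_1x_1^{-1}y_1^{-1},\qquad b=y_2x_2^{-1}y_2^{-1},\qquad w=ax_2.$$
Thus $c_1=x_1a$ and $\mu_2=x_1wb$. For $z\in C_{\vG}(w)$ define
$$z\cdot(x_1,y_1,x_2,y_2)=(x_1,\,zy_1,\,zx_2z^{-1},\,y_2z^{-1}).$$
This preserves $x_1$, $w$ and $b$, and replaces $c_1$ by $x_1zaz^{-1}$. It is a flow preserving $\mu_2$, and its twist $\tau_3$ lies in $\Gamma_2$.

Let $\tau_2$ act on the first handle. Then $w\circ\tau_2=y_1^{-1}w$, so $w\circ\tau_2\circ\tau_3=y_1^{-1}$. In particular, $w$ and $y_1^{-1}$ have the same distribution on each $R_2(d)$. Lemma~\ref{counts}(iii) gives
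\begin{equation}\label{wC}
\mathbf P_d(w\in\cC)\gg\varrho\qquad\text{for all }d\in G.
\end{equation}

The next two propositions are in characteristic zero. In each, the fiber $Z$ is irreducible and the map defining the fiber step is regular, by Lemmas~\ref{counts}(iv) and~\ref{smooth}.

\subsection{Generic boundary value}

\begin{prop}\label{generic2}
Let $Z$ be the geometric generic fiber of $\mu_2$. The fiber step of $c_1\colon Z\to\vG$ and the twist step of $w$ satisfy the hypotheses of Lemma~\ref{chains}.
\end{prop}

\begin{proof}
Generically, $V$ is the inverse image of a subvariety $V'\subseteq\vG$, and its generic point is generic in $\vG^4$ over $\C$. Translate the tangent space of $V'$ at its generic point $c_1$ to the identity. Let $\xi\in\fg$ be orthogonal to it for the Killing form.

Differentiating $x_1zaz^{-1}$ at $z=1$ shows that $(\Ad\,a-1)\xi$ is orthogonal to $\fg^{ax_2}$, at every generic point of the fiber over $c_1$. Applying elements of $\Gamma_1$ to the second handle, we can replace $x_2$ by $x_2y_2^j$ or by $x_2y_2x_2^{-1}$, without changing $a$ or $c_1$. By Lemma~\ref{span}, $\xi$ is fixed by $a$.

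Applying $\tau_2$ to the first handle replaces $a$ by $y_1^{-1}a$, so $\xi$ is also fixed by $y_1$. It is therefore fixed by $x_1$ as well, and $\xi=0$ by Lemma~\ref{smooth}. Thus $V'=\vG$, and the steps are transitive.

An invariant cover $L$ is induced from a cover of $\vG$. If the latter is non-trivial, it has a non-empty branch divisor $D$. By Lemma~\ref{smooth}, $c_1$ is smooth outside a subset of $Z$ of codimension at least $2$. So the branch divisor of $L$ is $c_1^{-1}(D)$, and this divisor is stable under $\tau_3^e$.

Specialize $D$ and take Galois conjugates, as in Corollary~\ref{cover1}. We obtain a non-empty hypersurface $\{f=0\}$ in $\vG^2$, with $f$ reduced, whose components dominate $\vG$ under multiplication. Its inverse image under $(c_1,c_2)$ is stable under $\tau_3^e$, and by Lemma~\ref{smooth} has reduced equation $f(c_1,c_2)$. By Lemma~\ref{hyper}, this function is constant along both steps, hence on $Z$. So $f$ is constant on the generic fiber of multiplication, a contradiction.
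\end{proof}

\subsection{Central boundary value}
Let $\ch\colon\vG\to T/W\cong\mathbb A^r$ be the adjoint quotient. It is smooth at regular elements. Its fibers are irreducible, and the regular elements are dense in each of them \cite{St}.

\begin{prop}\label{central2}
Let $r\ge2$, let $d$ be central, and let $Z=\mu_2^{-1}(d)$. The fiber step of $\pi=\ch\circ c_1$ and the twist step of $w$ satisfy the hypotheses of Lemma~\ref{chains}.
\end{prop}

\begin{proof}
Let $u,v\in T$, with $v$ regular. Put
$$x_1=u\sigma^{-1},\qquad a=\sigma,\qquad x_2=\sigma^{-1}v,\qquad b=v^{-1}\sigma u^{-1}d.$$
The elements $x_1^{-1},a,x_2^{-1},b$ all lie in $T\sigma$, so they are conjugate. Hence suitable $y_1,y_2$ exist, and we obtain a point $\rho_u\in Z$ with $c_1=u$ and $w=v$. The flow replaces $c_1$ by $u\cdot\sigma^{-1}z\sigma z^{-1}$, which runs over all of $T$.

Let $Z'$ be the set of points of $Z$ at which $w$ is regular semisimple and whose orbit under the flow dominates $T/W$. It is open and contains every $\rho_u$. Since $Z$ is irreducible, $Z'$ is dense, and the steps are transitive.

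An invariant cover $L$ is induced from a cover $L_0$ of $T/W$. Let $D$ be a prime divisor of $T/W$, and choose $u$ above a general point of $D$. At most one pair of roots $\pm\alpha$ is trivial on $u$.

At $\rho_u$, a vector fixed by $x_i$ and $y_i$ is fixed by $c_i$, which is $u$ or $u^{-1}d$. So it has non-zero components in at most two root spaces. By \eqref{cox}, a non-zero vector fixed by $x_i$ has non-zero components in at least $h\ge3$ root spaces. Lemma~\ref{smooth} now shows that $\mu_1$ is smooth at both handles. Hence $c_1\colon Z\to\vG$ is smooth, and so open, near $\rho_u$.

We can therefore find $\rho\in Z'$ at which $c_1$ is smooth, with $c_1(\rho)$ regular and $\pi(\rho)=\ch(u)$. Then $\pi$ is smooth at $\rho$. For general $z$, the point $\pi(z^e\cdot\rho)$ lies outside the branch locus of $L_0$. So $t^*L$ is unramified at the point $(\rho,z)$ of the twist step, and hence so is $s^*L$. Since $\pi\circ s$ is smooth there, $L_0$ is unramified along $D$.

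This holds for every $D$, and $\mathbb A^r$ is simply connected. Thus $L_0$ is trivial.
\end{proof}

\subsection{The giant orbit}

\begin{proof}[Proof of Theorem A for $g=2$ and of Theorem B(ii)]
In the first case, let $A\subseteq G^4$ be stable under $\Gamma_2$. In the second, let $A\subseteq R_2(d)$ be stable under $\Gamma_2\times G$, and let $\Ex_d$ denote evaluation at the given $d$. In both cases it suffices to prove \eqref{goal}.

Theorem~\ref{mix} applies by Proposition~\ref{generic2} or~\ref{central2}. Here $P_1$ belongs to the fiber step and $P_2$ to the twist step.

By Section 5 and Lemma~\ref{counts}(ii), with probability $1-O(q^{-\delta})$ both handles lie in $\cO_1$ and $c_1$ is regular semisimple. The group $\Gamma_2$ contains a copy of $\Gamma_1\times\Gamma_1$ acting on the two handles. So on this event, membership in $A$ depends only on $(c_1,d)$. In the second case it depends only on the conjugacy class of $c_1$, and so only on $\ch(c_1)$. Hence $1_A$ and $1_{A^c}$ are within $O(q^{-\delta})$ in $L^1$ of indicator functions fixed by $P_1$.

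Let $H=\{w\in\cC\}$. By \eqref{cage}, the indicators of $A\cap H$ and $A^c\cap H$ are fixed by $P_2$. Theorem~\ref{mix} gives
$$\Ex_d\bigl(\mathbf P_d(A\cap H)\mathbf P_d(A^c)+\mathbf P_d(A^c\cap H)\mathbf P_d(A)\bigr)\ll q^{-\delta}.$$
The expression in parentheses is at least $\mathbf P_d(H)\mathbf P_d(A)\mathbf P_d(A^c)$. Now \eqref{wC} implies \eqref{goal}.
\end{proof}

\section{Surfaces of higher genus}

\begin{proof}[Proof of Theorem B(i)]
Let $\rho$ be a random point of $R_g(d)$. For $i=1,\ldots,g-1$ in turn, replace handles $i$ and $i+1$ by a random pair of handles with the same product of commutators. Call the result $\rho'$. Each replacement preserves the uniform distribution on $R_g(d)$.

Since $g\ge3$, Lemma~\ref{counts}(ii) and Section 6 show that, with probability $1-O(q^{-\delta})$, both the old and the new pair lie in $\cO_2$ at every stage. They then lie in one orbit of the copy of $\Gamma_2$ which acts on these two handles. So $\rho$ and $\rho'$ lie in the same $\Gamma_g$-orbit with probability $1-O(q^{-\delta})$.

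For $i\le g-2$, the $i$th handle produced at stage $i$ is never changed again. By Lemma~\ref{counts}(ii), it is $O(q^{-1/2})$-close to uniform in $G^2$, whatever has happened before. The last stage chooses the last two handles uniformly, subject only to the condition $\mu_g=d$. Therefore the conditional distribution of $\rho'$ given $\rho$ is $O(q^{-1/2})$-close to a distribution which does not depend on $\rho$. As $\rho'$ is uniform, the pair $(\rho,\rho')$ is $O(q^{-1/2})$-close to uniform on $R_g(d)^2$.

Thus two independent random points of $R_g(d)$ lie in the same orbit with probability $1-O(q^{-\delta})$. This probability is at most the proportion of the largest orbit.
\end{proof}

\end{document}
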